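# The size of the sync basin: a proof of the Gaussian law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Wiley, Strogatz and Girvan conjectured in 2006 that the basin volumes of the twisted states of a ring of Kuramoto oscillators are Gaussian in the winding number $q$. We prove this for the nearest-neighbour ring of $n$ oscillators, for all $q=o(n)$. In particular, the sync basin has volume asymptotic to a constant times $n^{-1/2}$. The main step bounds the probability that a defect survives until time $T$, which is $\exp(-T^{1/2+o(1)})$. We also find the limiting basin volumes when the coupling range $k$ is at least of order $n/\sqrt{\log n}$. At that scale they are given by the winding number of an explicit Gaussian loop. Above it, the sync basin has volume $1-o(1)$.

## 1. Introduction

Consider $n$ identical oscillators on a ring, each coupled to $k$ neighbours on either side, with $2k+1\le n$:
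$$\dot\theta_j=\sum_{|m|\le k}\sin(\theta_{j+m}-\theta_j),\qquad j\in\mathbb Z/n\mathbb Z. \tag{1}$$
The *$q$-twisted states* $\theta_j=2\pi qj/n+\text{const}$ are equilibria, and $q=0$ is synchrony. Their stability and bifurcations have been analysed in detail, for example by Wiley, Strogatz and Girvan [1] and by Bick, Böhle and Kuehn [2]. This local theory does not say which state the system will reach. Let $V_{n,k}(q)$ be the probability that a uniformly random initial condition converges to a $q$-twisted state. The problem posed in [1] is to determine $V_{n,k}(q)$.

**Previous results.** From simulations, [1] conjectured that $V_{n,k}$ is Gaussian in $q$, with standard deviation about $0.2\sqrt{n/k}$. Later work concentrated on $k=1$.

- Delabays, Tyloo and Jacquod [3] proposed exponential decay in $|q|$ instead. Zhang and Strogatz [4] gave numerical support for the Gaussian law.
- Groisman, De Vita, Fernández Bonder and Zhang [5] showed that a phase difference never leaves $[-\pi/2,\pi/2]$ once it has entered. They proposed to deduce the Gaussian law from an exponential tail for the entry time, which they supported numerically and heuristically.
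- Groisman [6], who describes that argument as partially rigorous, proved a Gaussian law for $q=O(\sqrt n)$ with the sine replaced by a coupling that increases on all of $(-\pi,\pi)$. In that model the winding number is conserved. In (1) it is not.

To our knowledge, not even the order of magnitude of $V_{n,1}(0)$ had been proved.

**New results.** Throughout, $C$ and $\kappa$ denote positive constants that may change from line to line.

**Theorem 1 (Gaussian law).** *There is $\sigma>0$ such that, for every sequence of integers $q=q_n=o(n)$,*
$$V_{n,1}(q)=\frac1{\sqrt{2\pi\sigma^2n}}\exp\Big(-\frac{q^2}{2\sigma^2n}+o\Big(1+\frac{q^2}n\Big)\Big).$$
*Moreover, for each $\varepsilon>0$ there are $C,\kappa$ such that, for large $n$ and all $|q|\le(\frac14-\varepsilon)n$,*
$$\kappa n^{-1/2}e^{-Cq^2/n}\le V_{n,1}(q)\le Cn^{-1/2}e^{-\kappa q^2/n}.$$

The stable twisted states for $k=1$ are those with $|q|<n/4$. The constant $\sigma^2$ is given by the series (11).

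**Theorem 2 (lifetime of defects).** *Let $k=1$, and let $\tau_j$ be the first time at which $\cos(\theta_j-\theta_{j-1})\ge0$. On $\mathbb Z$, with independent uniform initial phases,*
$$e^{-C\sqrt T\log^2T}\le\mathbb P(\tau_0>T)\le Ce^{-\kappa\sqrt T}\qquad(T\ge2).$$
*On the ring, $\max_j\tau_j=(\log n)^{2+o(1)}$ with probability tending to one.*

So the exponential tail proposed in [5] fails for large $T$, but the true tail is small enough for the Gaussian law.

**Theorem 3 (long-range coupling).** *Suppose $k\sqrt{\log n}/n\to\beta\in(0,\infty]$. Let $\xi_m$ be independent standard complex Gaussians, and put*
$$G_\beta(y)=\sum_{m\in\mathbb Z}\xi_m\,e^{-\pi^2\beta^2m^2/3}e^{2\pi imy}\quad(y\in\mathbb R/\mathbb Z),\qquad G_\infty\equiv\xi_0 .$$
*Then, for every $q$, $V_{n,k}(q)$ converges to the probability that $G_\beta$ has winding number $q$ about $0$.*

For finite $\beta$ all these limits are positive, since any one Fourier mode dominates the rest with positive probability. For $\beta=\infty$ we get $V_{n,k}(0)\to1$. This includes the continuum regime of fixed $k/n$ studied in [1, 2]. There the nontrivial twisted states attract a vanishing fraction of phase space, even when they are stable. In particular, the dependence on $n/k$ alone that was observed in [1] does not persist for large $k$.

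We do not treat $2\le k\ll n/\sqrt{\log n}$, or the higher-order interactions of [2].

**Method.** For $k=1$, the difficulty is to show, uniformly in $n$, that no part of the ring lingers near a saddle. We show that the exit data of the defects are global coordinates for their initial values. We then use total positivity to show that this change of coordinates expands volume. This first gives a finite mean lifetime, and then, by a bootstrap, Theorem 2.

We use two standard facts.

**Fact A.** *Almost every solution of (1) converges to an equilibrium at which the Hessian of the energy $\sum_{i\sim j}(1-\cos(\theta_i-\theta_j))$ is positive semidefinite.*

Indeed, every orbit of an analytic gradient flow on a compact manifold converges [7]. The points whose orbits under a diffeomorphism converge to linearly unstable fixed points form a null set [8]. Apply this to the time-one map.

Second, let $D$ be a sum of $N$ indicators, each of probability at most $\varrho$, which can be split into $\chi$ classes of independent variables. Hölder's inequality gives
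$$\mathbb Ee^{D/\chi}\le e^{2N\varrho/\chi}. \tag{2}$$

## 2. Local estimates

In Sections 2–5, $k=1$. Let $\eta_j=\theta_j-\theta_{j-1}$ be the difference across *edge* $j$, lifted to $\mathbb R$, with initial value $x_j\in(-\pi,\pi)$. Write $p_j=\sin\eta_j$ and $c_j=\cos\eta_j$. Then
$$\dot\eta_j=\Delta p_j:=p_{j+1}-2p_j+p_{j-1}. \tag{3}$$
A *solution on an interval* $I$ satisfies (3) for $j\in I$, where the two values of $p$ just outside $I$ are arbitrary continuous functions with values in $[-1,1]$. Until Section 5, probabilities refer to independent uniform $(x_j)_{j\in\mathbb Z}$.

Call $2\pi s+[-\pi/2,\pi/2]$ the *$s$-th well*. An edge is *good* if $\eta_j$ is in a well, and *bad* (a defect) otherwise. We have
$$-2-2\sin\eta_j\le\dot\eta_j\le2-2\sin\eta_j,$$
so by scalar comparison an edge never leaves a well, as observed in [5]. Thus edge $j$ is bad exactly on $[0,\tau_j)$, and it can only enter a well with $|s|\le1$.

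The first lemma shows that an edge is unlikely to stay near the degenerate values $\pm\pi/2$.

**Lemma 4.** *There are $\delta\in(0,1)$ and functions $\Theta_j\ge1$ of $x$, with $\mathbb P(\Theta_j>T)\le Ce^{-\kappa\sqrt T}$, such that the following holds. If $T\ge\Theta_j$, then every solution on $[j-\sqrt T,j+\sqrt T]$ with data $x$ satisfies $\int_0^Tc_j^2\,dt\ge\delta T$.*

*Proof.* Take $j=0$. At interior sites,
$$\dot c_i=-p_i\Delta p_i\ge-\tfrac12\Delta(p^2)_i=\tfrac12\Delta(c^2)_i, \tag{4}$$
and $|\ddot c_i|\le32$. With $t_1=1/32$, this gives
$$c_i(t_1)\ge Y_i:=c_i(0)+t_1\dot c_i(0)-16t_1^2 .$$
The variable $Y_i$ is a bounded function of $x_{i-1},x_i,x_{i+1}$. Its mean is $1/64$, because $\mathbb E\dot c_i(0)=1$.

Put $\gamma=1/256$, and consider the probability weights $\mu_i=(L-|i|)_+/L^2$. Hoeffding's inequality on residue classes mod 3 shows that $\sum\mu_iY_i\ge2\gamma$ except with probability $3e^{-\kappa L}$. Let $L_0\ge1$ be least such that this holds for all integers $L\ge L_0$, and set $\Theta_0=(4L_0/\gamma)^2$. This has the required tail.

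For $T\ge\Theta_0$, take $L=\lfloor\gamma\sqrt T/4\rfloor$ and $U_i(t)=\frac12\int_{t_1}^tc_i^2$. By (4),
$$\Delta U_i(t)\le c_i(t)-c_i(t_1)\le2 .$$

Suppose first that $\sum\mu_ic_i(t)\le\gamma$ for some $t\in[t_1,T]$. At that time,
$$(U_L+U_{-L}-2U_0)/L^2=\sum\mu_i\Delta U_i\le-\gamma,$$
so $U_0(T)\ge\gamma L^2/2$.

Otherwise, Jensen's inequality gives $\sum\mu_iU_i(T)\ge\gamma^2T/4$. Since $U_i(T)-i^2$ is concave in $i$, we get $U_0(T)\ge\gamma^2T/4-L^2\ge\gamma^2T/8$. In both cases $U_0(T)\ge\kappa T$. ∎

Next we measure how much of the initial data is needed to decide the fate of an edge. The *level-$d$ cells* are the $2^d$ equal subintervals of $(-\pi,\pi)$; we ignore the null set of their endpoints. The *$r$-box of $x$ at $j$* consists of the $x'$ such that, for $|i-j|\le r$, the values $x'_i$ and $x_i$ lie in the same cell of level $r-|i-j|$.

Take two solutions on $[j-r,j+r]$ that start in the same box. Gronwall's inequality for $\max_i2^{r-|i-j|}|\eta_i-\eta_i'|$ gives
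$$|\eta_j(t)-\eta'_j(t)|\le8e^{6t}2^{-r}. \tag{5}$$

Say that $j$ is *$r$-decided* if all solutions on $[j-r,j+r]$ that start in this box have $\eta_j(r)$ in one and the same well. This property is monotone in the integer $r$. Let $R_j$ be the least such $r$ (or $\infty$), let $s_j$ be the index of the well, and put
$$\rho(r)=\mathbb P(R_0>r).$$
The event $\{R_j\le r\}$ and the variable $s_j\mathbf 1_{R_j\le r}$ depend only on the $r$-box. Under $x\mapsto-x$, $R_j$ is even and $s_j$ is odd. Every solution on $[j-R_j,j+R_j]$ with data $x$ has $\tau_j\le R_j$. There is a converse.

**Lemma 5.** *There is an integer $K$ with the following property. If $T\ge\Theta_j$ is an integer and some solution on $[j-KT,j+KT]$ with data $x$ has $\tau_j\le T$, then $R_j\le KT$.*

*Proof.* Choose $K\ge2/\delta$ with $8e^{12/\delta}2^{-K}\le\sqrt{\delta/2}$. Lemma 4 gives $\int_T^{2T/\delta}c_j^2\ge T$. So at some time in $[T,2T/\delta]$, $\eta_j$ is at distance at least $\sqrt{\delta/2}$ from the ends of its well. By (5), every solution starting in the $KT$-box is in that well at that time, and it stays there. ∎

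## 3. A volume inequality

The *chain of length $N\ge2$* is the system
$$\theta_0\equiv0,\qquad\dot\theta_i=p_{i+1}-p_i\quad(1\le i\le N),\qquad p_{N+1}=0 .$$
It gives a solution on $[1,N]$, with $p_0=p_1$. Fix a horizon $T>0$. For an initially bad edge, put
$$t_j=\tau_j\wedge T,\qquad A_j=\int_0^{t_j}|c_j|\,dt,\qquad\Gamma_j=(1+t_j)^{-3}\exp\Big(\frac{A_j^2}{14t_j}\Big).$$
In this section we represent bad initial values in $(\pi/2,3\pi/2)$.

**Proposition 6.** *There is an absolute constant $C$ such that, for all $N$, $T$ and $B\subset\{1,\dots,N\}$, and almost every choice of good initial values outside $B$,*
$$\int_{(\pi/2,3\pi/2)^B}\ \prod_{j\in B}\Gamma_j\;dx_B\le C^{|B|}.$$

*Proof.* **Step 1: the map $\Psi:x_B\mapsto(t_j,\eta_j(t_j))_{j\in B}$ is injective.**

Suppose two solutions have the same image. At every time $t<T$ they have the same bad edges, and corresponding good edges lie in the same well. Put $w=\eta-\eta'$ and $u=p-p'$. Then $\operatorname{sgn}u_j=\operatorname{sgn}w_j$ on good edges and $\operatorname{sgn}u_j=-\operatorname{sgn}w_j$ on bad edges. The function
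$$\mathcal N(t)=\sum_{\text{good}}|w_j|-\sum_{\text{bad}}|w_j|$$
is Lipschitz on $[0,T)$, because $w_j(t_j)=0$. Almost everywhere, as in Kato's inequality,
$$\dot{\mathcal N}=\sum_{j=1}^N\operatorname{sgn}(u_j)\Delta u_j=-\sum_{j=1}^N(\operatorname{sgn}u_{j+1}-\operatorname{sgn}u_j)(u_{j+1}-u_j)\le0 .$$
But $\mathcal N(0)=-\|w(0)\|_1$ and $\mathcal N(T^-)\ge0$. Hence $w(0)=0$.

**Step 2: change of variables.**

Let
$$J=\Big|\det\Big(\frac{\partial\eta_i}{\partial x_j}(t_i)\Big)_{i,j\in B}\Big|,$$
where the derivatives are taken at fixed time.

If $\dot\eta_j(\tau_j)=0$ for an initially bad edge, then $c_j$ and a neighbouring $c_i$ vanish simultaneously. This condition has codimension two, so the orbits that meet it form a null set. So do the orbits with some $c_j(T)=0$. Therefore, for almost every choice of the good values, $\Psi$ is smooth on an open set of full measure. On that set, $d\tau_j=-d\eta_j(\tau_j)/\dot\eta_j(\tau_j)$ whenever $\tau_j<T$.

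Each component of $\Psi$ lies in one of the three segments $(0,T)\times\{\pi/2\}$, $(0,T)\times\{3\pi/2\}$ and $\{T\}\times(\pi/2,3\pi/2)$. As $|\dot\eta_j|\le4$, the Jacobian of $\Psi$ with respect to arclength is at least $4^{-|B|}J$. The integral of $(1+t)^{-2}$ over the three segments is at most $2+\pi$. By injectivity,
$$\int J\prod_{j\in B}(1+t_j)^{-2}\,dx_B\le21^{|B|}. \tag{6}$$

**Step 3: a product lower bound for $J$.**

Fix a trajectory, and remove each $b$ from $B$ at time $t_b$, handling ties one at a time. Let $B(t)$ be the remaining set. The *cluster* of $b\in B(t)$ is the set of vertices $b\le i<b'$, where $b'$ is the next element of $B(t)\cup\{N+1\}$. Clusters only grow.

For $0\le t\le t_b$, let $v^b=(v^b_i)_{i\ge b}$ start from the indicator of the initial cluster of $b$ and solve
$$\dot v_i=\tilde c_i(v_{i-1}-v_i)+\tilde c_{i+1}(v_{i+1}-v_i)+|c_b|v_b\mathbf 1_{i=b}. \tag{7}$$
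Here $\tilde c_e=c_e\in[0,1]$ if both ends of edge $e$ lie in the current cluster of $b$, and $\tilde c_e=0$ otherwise. The vector $v^b$ is nonnegative and supported in that cluster. We claim that
$$J\ge\prod_{b\in B}v^b_b(t_b). \tag{8}$$
The proof adapts the Karlin–McGregor positivity of minors [9] to coefficients that change sign.

The linearised chain is
$$\dot\psi_i=c_i(\psi_{i-1}-\psi_i)+c_{i+1}(\psi_{i+1}-\psi_i),\qquad\psi_0=0,\quad c_{N+1}=0,$$
and $\partial\theta/\partial x_b$ is its solution starting from $\mathbf 1_{[b,N]}$. Let $\omega(0)=\bigwedge_{b\in B}\mathbf 1_{[b,N]}$. This is also the wedge product of the indicators of the initial clusters. Transport $\omega$ by the linearised flow, and when $b$ is removed, contract $\omega$ with the covector $\psi\mapsto\psi_b-\psi_{b-1}$. After all the contractions, $\omega$ is the scalar $\pm J$.

Let $\omega_I$, for $I\subset\{1,\dots,N\}$, be the coordinates of $\omega$. Put
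$$\epsilon_i=(-1)^{\#\{b\in B(t):\,b\le i\}},\qquad z_I=\omega_I\prod_{i\in I}\epsilon_i .$$
We have $\epsilon_{e-1}\epsilon_ec_e=|c_e|$, and moving an index to a vacant adjacent vertex does not reorder $I$. So, between contractions,
$$\dot z_I=-\sum_{i\in I}(c_i+c_{i+1})z_I+\sum_{I'}|c_{e(I,I')}|\,z_{I'}. \tag{9}$$
The last sum is over the sets $I'$ obtained by moving one element of $I$ across an edge $e(I,I')$ to a vacant vertex. The off-diagonal coefficients are nonnegative, so (9) has a comparison principle.

The contraction at $b$ gives
$$\omega_I^{\rm new}=(-1)^{\#\{i\in I:\,i<b\}}(\omega_{I\cup\{b\}}-\omega_{I\cup\{b-1\}}),$$
where terms with a repeated index or with index $0$ are omitted. Before the removal, $\epsilon_{b-1}=-\epsilon_b$. The removal flips $\epsilon_i$ for $i\ge b$. Hence
$$z_I^{\rm new}=(-1)^{|I|}\epsilon_b\,(z_{I\cup\{b\}}+z_{I\cup\{b-1\}}).$$
The sign is the same for all $I$. We discard such overall signs, here and at time $0$.

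If $I$ consists of one vertex $i_b$ from each current cluster, define
$$y_I=\prod_{b\text{ removed}}v_b^b(t_b)\prod_{b\in B(t)}v^b_{i_b}(t).$$
Otherwise put $y_I=0$. Then $y(0)=z(0)$. By (7), $y$ is a subsolution of (9). Indeed, the only terms of (9) missing from $\dot y$ are moves across bad edges and the diagonal terms $-c_{b'}$ at the right ends of clusters, and all of these are nonnegative.

When $b$ is removed, every nonzero $y_I^{\rm new}$ equals $y_{I\cup\{b\}}$. So the inequality $0\le y\le z$ is preserved both by the flow and by the contractions. At the end it gives (8).

**Step 4: each factor is large.**

Write $v=v^b$ and $a(t)=|c_b(t)|$, and shift indices so that the cluster starts at $0$. The differences $d_i=v_{i-1}-v_i$, $i\ge1$, satisfy
$$\dot d_i=\tilde c_{i-1}d_{i-1}-2\tilde c_id_i+\tilde c_{i+1}d_{i+1},$$
with $\tilde c_0d_0$ replaced by $av_0\ge0$. They start nonnegative, so they stay nonnegative.

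Fix an integer $\ell\ge1$. Let $h_i=\cos\frac{\pi(i+1/2)}{2\ell+1}$ for $-1\le i\le\ell$, and $h_i=0$ for $i>\ell$. Then $h$ is nonincreasing, $h_{-1}=h_0$, $h_\ell=0$, and $\Delta h_i\ge-3\ell^{-2}h_i$ for $i\ge0$. The sum $H=\sum_{i\ge0}h_iv_i$ satisfies $H\le\ell h_0v_0$ and $H(0)\ge h_0$. Since $\tilde c_i\le1$,
$$\dot H=ah_0v_0-\sum_{i\ge1}\tilde c_id_i(h_{i-1}-h_i)\ge ah_0v_0+\sum_{i\ge0}v_i\Delta h_i\ge\Big(\frac a\ell-\frac3{\ell^2}\Big)H .$$
Consequently
$$v^b_b(t_b)\ge\ell^{-1}\exp(A_b/\ell-3t_b/\ell^2).$$

If $A_b^2\ge t_b$, take $\ell=\lceil6t_b/A_b\rceil\le7t_b/A_b\le7\sqrt{t_b}$. Otherwise take $\ell=\lceil\sqrt{t_b}\,\rceil$. In both cases
$$v_b^b(t_b)\ge\kappa(1+t_b)^{-1}\exp\big(A_b^2/(14t_b)\big).$$
Together with (6) and (8), this proves the proposition. ∎

## 4. The lifetime of defects

**Proposition 7.** $\rho(r)\le Ce^{-\kappa\sqrt r}$.

*Proof.* **Step 1: $\mathbb ER_0<\infty$.**

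Run the chain of length $N$ with an integer horizon $T$. For initially good edges, set $t_j=0$ and $\Gamma_j=1$. Summing Proposition 6 over $B$ gives $\mathbb E\prod_j\Gamma_j\le C^N$. By Jensen's inequality,
$$\sum_j\mathbb E\log\Gamma_j\le CN .$$

Let $j$ be more than $KT$ from the ends. If $t_j\ge\Theta_j$, Lemma 4 gives $A_j\ge\delta t_j$. So in all cases
$$\log\Gamma_j\ge\tfrac{\delta^2}{14}(t_j-\Theta_j)-3\log(1+t_j)\ge\kappa t_j-C\Theta_j .$$
Also $R_j\wedge T\le K\lceil\max(t_j,\Theta_j)\rceil$. This is trivial if the ceiling is at least $T$, and otherwise it is Lemma 5. Thus $\mathbb E\log\Gamma_j\ge\kappa\,\mathbb E(R_0\wedge T)-C$.

For the remaining $O(T)$ edges, $\log\Gamma_j\ge-3\log(1+T)$. Letting $N\to\infty$ and then $T\to\infty$ gives $\mathbb ER_0<\infty$. In particular,
$$t\rho(t)\to0\qquad(t\to\infty). \tag{10}$$

**Step 2: bootstrap.**

Let $T$ be a large integer, let $N=2KT+1$, and let $j$ be the middle edge of the chain. By Lemma 5,
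$$\rho(KT)\le\mathbb P(\Theta_j>T)+\mathbb P(E),\qquad E=\{\tau_j>T,\ \Theta_j\le T\}.$$
Put $t_0=\lfloor T^{1/4}\rfloor$, $\varepsilon=\delta^2/500$ and $m=\varepsilon T/t_0$. Let $B^*$ be the set of bad edges at time $t_0$. Then
$$|B^*|\le2t_0+\#\{1\le i\le N:R_i>t_0\}.$$
By (10), $N\rho(t_0)=o(m)$. So (2), with $\chi=2t_0+1$, gives $\mathbb P(|B^*|>m)\le e^{-\kappa\sqrt T}$.

In the variables $\eta$ and the $\ell^1$ norm, the vector field is 4-Lipschitz and its divergence is 2-Lipschitz. By Liouville's formula, the logarithm of the density of $\eta(t_0)$ mod $2\pi$ is Lipschitz with constant $\Lambda=e^{4t_0}$. Since $\int_{-\pi}^\pi e^{-\Lambda|u|}du\ge1/\Lambda$, for each fixed $B$ the conditional density of $\eta_B(t_0)$ given the other coordinates is at most $\Lambda^{|B|}$.

Restart the chain at time $t_0$, with horizon $T-t_0$. On $E\cap\{B^*=B\}$, Lemma 4 gives $A_j\ge\delta T-t_0\ge\delta T/2$, and hence
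$$\prod_{i\in B}\Gamma_i\ge(1+T)^{-3|B|}e^{\delta^2T/56}.$$
Apply Proposition 6 and sum over the at most $(N+1)^m$ sets $B$ with $|B|\le m$:
$$\mathbb P(E,\ |B^*|\le m)\le(CN\Lambda T^3)^me^{-\delta^2T/56}=e^{(4\varepsilon-\delta^2/56+o(1))T}\le e^{-\kappa T}.$$
Altogether $\rho(KT)\le Ce^{-\kappa\sqrt T}$. The proposition follows because $\rho$ is nonincreasing. ∎

*Proof of Theorem 2.* The upper bound follows from $\tau_0\le R_0$.

For the lower bound, put $\varepsilon=1/(100T)$. Choose an integer $L\le C\sqrt T\log T$ with $2e^{2+(1-L)/\sqrt T}\le\varepsilon^2$. Consider the event that $x_0-\pi/2\in(\varepsilon,2\varepsilon)$ and $\pi/2-x_i\in(0,\varepsilon)$ for $0<|i|<L$. Its probability is at least $e^{-C\sqrt T\log^2T}$.

On this event, $u_i=1-p_i$ solves $\dot u_i=c_i\Delta u_i$, with $0\le c_i\le1$ for $0<|i|<L$. As long as $\eta_0-\pi/2\in(0,3\varepsilon)$, the maximum principle gives
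$$0\le u_i\le5\varepsilon^2+2\exp\big(2t/T+(|i|-L)/\sqrt T\big)\qquad(|i|\le L).$$
So $|\dot\eta_0|\le12\varepsilon^2$ at such times $t\le T$. Since $12\varepsilon^2T<\varepsilon$, it follows that $\tau_0>T$.

On the ring, any $n-1$ of the $x_j$ are independent and uniform. A union bound gives $\max\tau_j\le C\log^2n$ with probability tending to one. For $T=\kappa\log^2n/(\log\log n)^4$, the event above has probability at least $n^{-1/2}$. With probability tending to one, it therefore occurs in one of $n^{1-o(1)}$ disjoint windows. ∎

## 5. Proof of Theorem 1

### 5.1 The winding number as a sum of local terms

On $\mathbb Z$, put
$$X_j=\frac{x_j}{2\pi}-s_j,\qquad X_j^r=\frac{x_j}{2\pi}-s_j\mathbf 1_{R_j\le r}.$$
These variables are bounded, and centred by symmetry. Truncating at radius $\lfloor|j|/3\rfloor$ shows that $|\mathbb EX_0^rX_j^r|\le C\rho(\lfloor|j|/3\rfloor)$, uniformly in $r$. Hence
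$$\sigma^2:=\sum_{j\in\mathbb Z}\mathbb EX_0X_j \tag{11}$$
converges absolutely, and $\operatorname{Var}(X_1^r+\dots+X_b^r)/b\to\sigma^2$ as $r,b\to\infty$.

From now on, $x\in(-\pi,\pi)^n$ is extended periodically. Let $\mathbb P$ be the law under which $x_1,\dots,x_n$ are independent and uniform. Let $\mathbb P^\circ$ be the law induced by uniform phases on the ring. Under $\mathbb P^\circ$, the values $x_1,\dots,x_{n-1}$ are independent and uniform, and $\sum x_j\in2\pi\mathbb Z$. The two laws can be coupled to differ only in $x_n$.

At an equilibrium all $p_j$ are equal, and so all $|c_j|$ are equal. The Hessian is the form $\sum c_jw_j^2$ on $\{\sum w_j=0\}$. If some $c_j<0$, this form is negative at the vector with $w_j=1-n$ and all other entries equal to $1$.

By Fact A, the limit is therefore almost surely a $Q$-twisted state with $|Q|\le n/4$, and $V(q):=V_{n,1}(q)=\mathbb P^\circ(Q=q)$. Since $\sum\eta_j$ is conserved, $Q$ equals $\sum x_j/2\pi$ minus the sum of the indices of the limiting wells. Thus
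$$|Q-S|\le D,\qquad\text{where } S=\sum_{j=1}^nX_j^r,\quad D=\#\{1\le j\le n:R_j>r\}. \tag{12}$$

Let $\lambda=\lambda_n\to0$ with $\lambda\ge\kappa n^{-1/2}$. Put $r=\lfloor\lambda^{-1/4}\rfloor$ and $\mathcal A=\{D=0\}$. By Proposition 7, $\rho(r)=o(\lambda^2)$.

**Lemma 8.** *For every fixed real $u$,*
$$\log\mathbb E[e^{u\lambda S};\mathcal A]=(\tfrac12\sigma^2u^2+o(1))n\lambda^2,\qquad\log\mathbb E^\circ e^{u\lambda Q}\le(\tfrac12\sigma^2u^2+o(1))n\lambda^2 .$$

*Proof.* Cut the ring into blocks with lengths between $r^3$ and $2r^3$. Write $S=S'+S''$, where $S'$ collects the terms whose window $[j-r,j+r]$ lies in one block.

The contributions of the blocks to $S'$ are independent, centred and of size $O(r^3)=o(1/\lambda)$. Taylor expansion gives
$$\log\mathbb Ee^{u\lambda S'}=(\tfrac12\sigma^2u^2+o(1))n\lambda^2 .$$
The remainder $S''$ is a sum of at most $n/r^3$ independent centred variables of size $O(r)$. So $\log\mathbb Ee^{u\lambda S''}=O(n\lambda^2/r)$.

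Tilt $\mathbb P$ by $e^{u\lambda S'}$. The blocks stay independent, and the density of each changes by a factor $1+o(1)$. The event that a given block contains a $j$ with $R_j>r$ has tilted probability at most $Cr^3\rho(r)$. It is independent of the family of all but four of the other such events. By the Lovász local lemma [10], $\mathcal A$ has tilted probability at least $e^{-Cn\rho(r)}=e^{-o(n\lambda^2)}$. So the estimate for $S'$ also holds with the expectation restricted to $\mathcal A$.

Now apply Hölder's inequality to $S=S'+S''$ and to $S'=S-S''$, with the exponent on the first term arbitrarily close to 1. This gives the first claim, with or without the restriction to $\mathcal A$.

For the second claim, (2) with $\chi=O(r)$ and Jensen's inequality give
$$\log\mathbb Ee^{|u|\lambda D}\le2|u|\lambda n\rho(r)=o(n\lambda^2).$$
Changing $x_n$ alters $\lambda S$ and $\lambda D$ by $O(\lambda r)=o(1)$. Now use (12) and Hölder's inequality again. ∎

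### 5.2 Smoothing

To estimate a single value $V(q)$, we use the digits of $x$ that are not needed to decide any edge. Let
$$d_i=\max_j\big((R_j\wedge r)-|i-j|\big)\ge0,$$
and let $\Pi(x)$ be the product of the level-$d_i$ cells containing $x_i$. If $x\in\mathcal A$, every $x'\in\Pi(x)$ has the same $R_j$ and $s_j$ as $x$, and so $\Pi(x')=\Pi(x)$. These boxes therefore partition $\mathcal A$. Under $\mathbb P$, conditionally on such a box $\Pi$,
$$S=M_\Pi+\sum_i2^{-d_i}U_i,$$
where $M_\Pi$ is a constant and the $U_i$ are independent and uniform on $(-\frac12,\frac12)$.

Fix an integer $d$ with $\sum_j\rho(d+|j|)\le1/8$, so that $\mathbb P(d_i>d)\le1/8$. Let $\mathcal A'\subset\mathcal A$ be the union of the boxes in which $d_i\le d$ for at least $n/2$ indices. Each $d_i$ depends only on coordinates within distance $2r$ of $i$. So (2) and the coupling give
$$\mathbb P(\mathcal A\setminus\mathcal A')+\mathbb P^\circ(\mathcal A\setminus\mathcal A')\le Ce^{-\kappa n/r}. \tag{13}$$

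For $\Pi\subset\mathcal A'$, let $g_\Pi$ be the density of $S-M_\Pi$. It is a convolution of even unimodal densities, so it is even and nonincreasing on $[0,\infty)$. Its Fourier transform is bounded by $|\sin(au)/(au)|^{n/(2d+2)}$ for some $a\in[2^{-d-1},\frac12]$. Fourier inversion gives
$$g_\Pi\le Cn^{-1/2},\qquad|g_\Pi'|\le C/n .$$
The same bounds hold for
$$F(y)=\mathbb E[g_\Pi(y-M_\Pi);\mathcal A'],$$
which is the density of $S$ on $\mathcal A'$.

On each box, $S-\sum x_j/2\pi$ is a constant integer. Also $x_n/2\pi$ has density one. Integrating first over $x_n$ therefore shows that $F(q)=\mathbb P^\circ(\mathcal A',Q=q)$ for integers $q$. Hence
$$0\le V(q)-F(q)\le n\rho(r)+Ce^{-\kappa n/r}. \tag{14}$$

### 5.3 Conclusion

By symmetry and by passing to subsequences, the first assertion of Theorem 1 reduces to two cases: $q=O(\sqrt n)$, and $\sqrt n\ll q\ll n$.

**The central range.** Take $\lambda=n^{-1/2}$. By Lemma 8 and (13), the measures $\sqrt nF(\sqrt n\,y)\,dy$ converge weakly to $N(0,\sigma^2)$. Their densities are uniformly bounded, so $\sigma>0$. The densities are also uniformly Lipschitz, so they converge locally uniformly to the Gaussian density. With (14), this proves the claim for $q=O(\sqrt n)$.

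**Upper bound for $\sqrt n\ll q\ll n$.** Take $\lambda=q/(\sigma^2n)$. If $q^2/n\ge\log^2n$, the bound $V(q)\le e^{-\lambda q}\mathbb E^\circ e^{\lambda Q}$ suffices, because the prefactor is absorbed in the error term.

Otherwise $r\ge n^{1/9}$, and the error in (14) is negligible. For all $y$,
$$e^{\lambda y}g_\Pi(y)\le Cn^{-1/2}e^{\lambda\sqrt n}\int e^{\lambda y'}g_\Pi(y')\,dy'.$$
For $y\ge\sqrt n$ this follows from monotonicity of $g_\Pi$ on $[y-\sqrt n,y]$. For $y<\sqrt n$ it holds because the integral is at least 1. Thus
$$F(q)\le Cn^{-1/2}e^{\lambda\sqrt n-\lambda q}\,\mathbb E[e^{\lambda S};\mathcal A].$$
Since $\lambda\sqrt n=o(n\lambda^2)$, Lemma 8 gives the upper bound.

**Lower bound for $\sqrt n\ll q\ll n$.** Fix a small $\varepsilon>0$ and take $\lambda=(1+\varepsilon)q/(\sigma^2n)$. Let $Z=\mathbb E[e^{\lambda S};\mathcal A]$, and let $\mathbb P_\lambda$ have density $Z^{-1}e^{\lambda S}\mathbf 1_{\mathcal A}$. This measure has three properties.

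- By Lemma 8 with $u$ near 1 and Chernoff's bound, $S/q\to1+\varepsilon$ in probability.
- By (13), $|S|\le2n$ and $\lambda r\to0$, we have $\mathbb P_\lambda(\mathcal A')\to1$.
- On $\mathcal A'$, $\mathbb E[e^{\lambda S}\mid\Pi]\ge e^{\lambda M_\Pi+\kappa n\lambda^2}$. Hence $\mathbb E_\lambda[e^{-\lambda(S-M_\Pi)};\mathcal A']\le e^{-\kappa n\lambda^2}$. By Markov's inequality, $S-M_\Pi\ge\kappa n\lambda/2$ with probability tending to one. Here $\kappa$ does not depend on $\varepsilon$.

So, for small $\varepsilon$ and large $n$, the event
$$\mathcal E=\mathcal A'\cap\{M_\Pi\le q\le S\le(1+2\varepsilon)q\}$$
has $\mathbb P_\lambda(\mathcal E)\ge\frac12$. When $M_\Pi\le q\le y$, we have $g_\Pi(y-M_\Pi)\le g_\Pi(q-M_\Pi)$. Therefore
$$2\varepsilon qF(q)\ge\mathbb P(\mathcal E)\ge\tfrac12Ze^{-(1+2\varepsilon)\lambda q}=\exp\Big(-\big((1+\varepsilon)(1+3\varepsilon)+o(1)\big)\frac{q^2}{2\sigma^2n}\Big).$$
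We have $V(q)\ge F(q)$ and $\log(q/\sqrt n)=o(q^2/n)$, and $\varepsilon$ is arbitrary. This proves the lower bound.

**The two-sided bounds.** The first assertion holds along every sequence $q=o(n)$. So it implies the two-sided bounds for large $n$ and $|q|\le\varepsilon_0n$, for some $\varepsilon_0>0$.

Now let $\varepsilon_0n\le|q|\le(\frac14-\varepsilon)n$. Fix $r$ with $\rho(r)\le\varepsilon_0/10$. Then (12), (2) and Hoeffding's inequality on classes of independent terms give $V(q)\le e^{-\kappa n}$.

Conversely, suppose every $x_j$ is within $\varepsilon$ of $2\pi q/n$ and $\sum x_j=2\pi q$. Then all edges start good, so $Q=q$. This event has $\mathbb P^\circ$-probability $(\varepsilon/\pi)^ng(0)$, where $g$ is an even unimodal density supported on an interval of length at most $n$. So $V(q)\ge e^{-Cn}$. This completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 3

For long-range coupling, the winding number is selected while the local mean field is still small and evolves linearly.

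Put $h=k/n$, so that $h\ge\kappa(\log n)^{-1/2}$. Let $W$ be the operator that averages over the $2k+1$ nearest sites. Put $z_j=e^{i\theta_j}$, $\zeta=z(0)$ and $Z=Wz$. After rescaling time, (1) reads
$$\dot z_j=Z_j-\bar Z_jz_j^2 .$$
In this section $\|\cdot\|$ is the maximum norm, and
$$L=(\log n)^{1/8},\qquad t_1=\tfrac12\log n-L,\qquad t_2=t_1+4L,\qquad\phi(t)=\int_0^t\|Z\| .$$

Let $M_{j,t}$ be the flow of $\dot y=Z_j(t)-\bar Z_j(t)y^2$. As in [11], it is a Möbius automorphism of the unit disc. Then $z_j(t)=M_{j,t}(\zeta_j)$, and $a_j(t):=M_{j,t}(0)$ is the mean of $M_{j,t}$ over the unit circle.

We work on the following event. For every interval $I$ of indices and every continuous $f$ on the unit circle with total variation at most $4\pi$,
$$\Big|\sum_{j\in I}\big(f(\zeta_j)-\textstyle\int f\big)\Big|\le C\sqrt{|I|}\log n, \tag{15}$$
where $\int f$ is the mean of $f$. Its probability tends to one, by the Dvoretzky–Kiefer–Wolfowitz inequality, a union bound over $I$, and integration by parts.

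**Step 1: the linear stage.**

Let $\Lambda=\log^2n$. By (15), $\|W\zeta\|\le\Lambda n^{-1/2}$, and $W\zeta$ varies by at most $n^{-3/4+o(1)}$ on intervals of length $\sqrt n$. We have $\dot Z=WZ-W(z^2\bar Z)$ and $\|z-\zeta\|\le2\phi$. Split
$$z^2\bar Z=(z^2-\zeta^2)\bar Z+\zeta^2\,\overline{W(z-\zeta)}+\zeta^2\,\overline{W\zeta}.$$
For the second term, use (15) and summation by parts; the increments of $W(z-\zeta)$ are at most $2\phi/k$. For the third, use (15) on blocks of length at most $\sqrt n$. This gives
$$\|W(z^2\bar Z)\|\le4\phi\|Z\|+n^{-1/3}\phi+n^{-2/3}.$$

Suppose $t\le t_1$ and $\|Z(s)\|\le2\Lambda e^sn^{-1/2}$ for $s\le t$. Duhamel's formula gives, for large $n$,
$$\|Z(t)-e^{tW}W\zeta\|\le\frac{e^t}{\sqrt n}\big(16\Lambda^2e^{-L}+2\Lambda tn^{-1/3}+n^{-1/6}\big)\le\frac{e^t}{\sqrt n}\,e^{-L/2}.$$
By continuity, both bounds hold up to $t_1$. Integrating $\dot a=Z-\bar Za^2$, with $\|a\|\le2\phi$, we obtain
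$$a(t_1)=(e^{t_1W}-I)\zeta+O(e^{-3L/2}).$$

The eigenvalues of $W$ are $w_m=\frac1{2k+1}\sum_{|l|\le k}\cos(2\pi ml/n)$, for $|m|\le n/2$. They satisfy
$$1-w_m\ge\kappa m^2h^2\quad(|m|\le1/h),\qquad|w_m|\le\frac1{4|m|h}\quad(m\ne0).$$
Put $\xi_m^{(n)}=n^{-1/2}\sum_j\zeta_je^{-2\pi imj/n}$, so that $\mathbb E|\xi^{(n)}_m|\le1$. The $m$-th Fourier coefficient of $e^L(e^{t_1W}-I)\zeta$ is $\xi_m^{(n)}(e^{-t_1(1-w_m)}-e^{-t_1})$. For $|m|>1/h$, the bracket has modulus at most $t_1|w_m|e^{-3t_1/4}$. So by Markov's inequality, with probability tending to one,
$$e^La_j(t_1)=G^{(n)}(j/n)+O(e^{-L/2}),\qquad G^{(n)}(y):=\sum_{|m|\le1/h}\xi_m^{(n)}e^{-t_1(1-w_m)}e^{2\pi imy}. \tag{16}$$

By the central limit theorem, the $\xi_m^{(n)}$ converge jointly in law to the $\xi_m$. For fixed $m\ne0$, $t_1(1-w_m)\to\pi^2\beta^2m^2/3$. The coefficients $e^{-t_1(1-w_m)}$ in (16) are at most $e^{-\kappa m^2}$. Hence $G^{(n)}\to G_\beta$ in law in $C^1$. Moreover,
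$$\mathbb E\big[L\sqrt h\,\|(G^{(n)})'\|\big]\le CL\sqrt h\,e^{-\kappa h^2\log n}\le CL(\log n)^{-1/4}\to0 .$$

The loop $G_\beta$ is $C^1$ and its values have a bounded density in the plane, so almost surely it has no zero. After discarding an event of arbitrarily small probability, we may therefore assume that, for a fixed $\mu>0$,
$$\mu\le|G^{(n)}|\le1/\mu,\qquad Lh\,\|(G^{(n)})'\|=o(\sqrt h). \tag{17}$$
Constants may now depend on $\mu$. The winding number is continuous on loops that avoid $0$. So it remains to show that the solution converges to the twisted state with the winding number of $G^{(n)}$.

**Step 2: saturation.**

We have $\phi(t_2)\le1+4L$ and $|Z_i-Z_j|\le|i-j|/k$. By Gronwall's inequality, $M_{i,t}$ and $M_{j,t}$ differ by at most $n^{-1/2+o(1)}$ on the closed disc when $|i-j|\le\sqrt n$ and $t\le t_2$. Applying (15) to these maps on blocks of length at most $\sqrt n$ gives
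$$\|Z-Wa\|\le n^{-1/5}\qquad(t\le t_2). \tag{18}$$

Rewrite the equation for $a$ as
$$\dot a_j=(1+|a_j|^2)Z_j-2\operatorname{Re}(\bar Z_ja_j)\,a_j .$$
Replacing the first $Z_j$ by $(Wa)_j$, we get $\dot a=\mathsf L(t)a+O(n^{-1/5})$. The real matrix $\mathsf L+2I$ has nonnegative entries, range $k$, and row sums at most 6.

The propagator $U$ of $\mathsf L$ from $t_1$ to $t\le t_2$ is therefore nonnegative, with $U_{jj}\ge e^{-8L}$. By its series expansion, if $C$ is large, the entries of a row at distance more than $CLk$ from the diagonal sum to at most
$$\sum_{l>CL}\frac{(24L)^l}{l!}\le e^{-9L}.$$
The forcing term contributes $n^{-1/5+o(1)}$. With (16) and (17), this yields
$$e^La_j(t)=\Big(\sum_iU_{ji}\Big)\big(G^{(n)}(j/n)+o(\sqrt h)\big)\qquad(t_1\le t\le t_2). \tag{19}$$

In particular, $|a_j|\ge\kappa e^{-9L}$, and the arguments of $a_i$ and $a_j$ differ by $o(\sqrt h)$ whenever $i$ and $j$ are coupled. At an index that minimises $|a_j|$, (18) then gives $\operatorname{Re}(\bar a_jZ_j)\ge\frac12|a_j|^2$. We also have
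$$\tfrac d{dt}|a_j|^2=2\operatorname{Re}(\bar a_jZ_j)(1-|a_j|^2).$$
So $y=\min_j|a_j|^2$ satisfies $\dot y\ge y(1-y)$ almost everywhere. As $y(t_1)\ge\kappa e^{-2L}$, it follows that $1-y(t_2)\le Ce^{-2L}=o(h)$.

Let $g_j=G^{(n)}(j/n)/|G^{(n)}(j/n)|$. At time $t_2$, (18) and (19) now give
$$\sum_iW_{ji}|z_i-g_j|^2=2-2\operatorname{Re}(\bar g_jZ_j)=o(h),$$
uniformly in $j$. Also $|g_i-g_j|^2=o(h)$ for coupled pairs. Summing over $j$, the energy satisfies
$$\mathcal H:=\sum_{i,j}W_{ij}|z_i-z_j|^2=o(k).$$

**Step 3: the final state.**

The energy is nonincreasing, so $\mathcal H=o(k)$ for all $t\ge t_2$. Any $k+1$ consecutive oscillators are pairwise coupled, so the empirical variance of their values $z_i$ is $O(\mathcal H/k)=o(1)$. By overlapping such blocks, the same holds for any $4k+1$ consecutive oscillators. Thus $|Z_j|=1-o(1)$ for all $j$, and $|Z_i-Z_j|=o(1)$ for coupled pairs.

The closed polygon $(Z_j)$ therefore avoids the origin for all $t\ge t_2$. Its winding number stays equal to its value at $t_2$, which is the winding number of $G^{(n)}$.

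By Fact A, the limit is almost surely an equilibrium whose Hessian has nonnegative diagonal. This means that $\operatorname{Im}(\bar z_jZ_j)=0$ and $\operatorname{Re}(\bar z_jZ_j)>0$, so $z_j=Z_j/|Z_j|$. Hence all coupled phases differ by $o(1)$ in the limit.

Let $\eta_j\in(-\pi,\pi)$ be the limiting phase increments. Subtracting the equilibrium equations at $j$ and $j-1$ gives
$$\sum_{|m|\le k}b_{jm}(\eta_{j+m}-\eta_j)=0,$$
with all $b_{jm}>0$ by the mean value theorem. By the maximum principle, $\eta$ is constant. So the limit is a twisted state, and its winding number is that of $G^{(n)}$. ∎
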